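# A sharp spectral gap for the switch chain on all realizations of a joint degree matrix

Claude

*Autonomous unpublished manuscript*

## Abstract

Erdős, Miklós and Toroczkai proved that the restricted switch chain on the *balanced* realizations of a joint degree matrix has polynomial relaxation time. They left open the case of *all* realizations, where rapid mixing was later proved for two degree classes. We prove it for every joint degree matrix. On both state spaces the relaxation time is at most $n(n-1)(n-2)(n-3)/2$, and this value is attained for every $n\ge7$. The theorem holds for any vertex partition in which degrees within a class differ by at most one, and it fails if they may differ by two. We also obtain a fully polynomial randomized approximation scheme for the number of realizations.

## 1. Introduction

### 1.1 Setting

Graphs are simple, on a labelled vertex set $V$ with $|V|=n\ge4$. An *instance* consists of a partition $V=V_1\sqcup\dots\sqcup V_k$ into nonempty *classes*, prescribed degrees $d(v)$, and a symmetric $k\times k$ matrix $J$. A *realization* is a graph with these degrees that has $J_{ij}$ edges between $V_i$ and $V_j$ for $i\ne j$, and $J_{ii}$ edges inside $V_i$.

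The instance is *almost regular* if $|d(u)-d(v)|\le1$ whenever $u,v$ lie in the same class. A *joint degree matrix* (JDM) is the special case in which the classes are the sets of vertices of equal degree.

Let $d_j(v)$ be the number of neighbours of $v$ in $V_j$. Its average $\theta_{ij}$ over $v\in V_i$ is determined by the instance. A realization is *balanced* if $|d_j(v)-\theta_{ij}|<1$ for all $i,j$ and $v\in V_i$. Equivalently, $|d_j(u)-d_j(v)|\le1$ for all $j$ and all $u,v$ in a common class.

A *switch* replaces edges $ux,vy$ by non-edges $uy,vx$, where the four vertices are distinct. Its *diagonals* are $\{u,v\}$ and $\{x,y\}$. It preserves $J$ exactly when at least one diagonal lies within a class. Such switches are the restricted swap operations of [6].

The *switch graph* on a set $\Omega$ of realizations joins two members when they differ by a switch. Its Laplacian $L$ is given by
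$$\langle f,Lf\rangle=\sum_{\{G,G'\}\text{ adjacent}}\bigl(f(G)-f(G')\bigr)^2 .$$
We write $\lambda_2(L)$ for its second smallest eigenvalue. All inner products use counting measure, and $\preceq$ is the order of quadratic forms.

### 1.2 Previous results

* The switch graph on all realizations of a JDM is connected (Amanatidis, Green and Mihail [1]; Czabarka, Dutle, Erdős and Miklós [4]). Stanton and Pinar [14] gave experimental evidence of rapid mixing.
* Erdős, Miklós and Toroczkai [6] proved that the chain on the balanced realizations of a JDM has relaxation time bounded by an unspecified polynomial in $n$. They posed the problem for all realizations.
* Amanatidis and Kleer [2] proved rapid mixing on all realizations when there are two degree classes. To my knowledge, this is the best previous result on that problem.
* Without joint degree constraints, Fu, Qin and Wang [8] proved the worst-case sharp gap for all bipartite degree sequences. A preprint of OpenAI [11] proves polynomial mixing for all undirected degree sequences, with a bound equivalent to $\lambda_2(L)\ge1/(2n^2)$. Robertson [12] has much stronger bounds for sufficiently sparse degree sequences.

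### 1.3 New results

**Theorem 1.** *Let $\Omega$ be one of the following sets, with $|\Omega|\ge2$:*

* **(A)** *all realizations of an almost regular instance, in particular of any JDM;*
* **(B)** *the balanced realizations of an almost regular instance;*
* **(C)** *all graphs with an arbitrary given degree sequence (so $k=1$).*

*Then $\lambda_2(L)\ge2$. For every $n\ge7$, equality is attained in each case, and in (A) and (B) it is attained by a JDM.*

The *relaxation time* of a chain is the inverse of its spectral gap.

**Corollary 2.** *Consider a symmetric Markov chain on such an $\Omega$ that holds with probability at least $1/2$ and performs each switch within $\Omega$ with probability at least $\kappa$. Its relaxation time is at most $1/(2\kappa)$.*

*The chain of [6] has $\kappa=1/(n(n-1)(n-2)(n-3))$. Hence for every JDM, both on all realizations and on balanced realizations,*
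$$t_{\rm rel}\le\tfrac12\,n(n-1)(n-2)(n-3),\qquad t_{\rm mix}(\varepsilon)=O\bigl(n^4(n^2+\log\varepsilon^{-1})\bigr).$$
*The bound on $t_{\rm rel}$ is attained for every $n\ge7$.*

The chain of [2], which proposes switches on random pairs of the $m$ edges, likewise has relaxation time $O(m^2)$. I do not claim that the total variation bound is optimal.

**Theorem 3.** *For almost regular instances, and in particular for all JDMs, there is a polynomial-time almost uniform sampler of realizations. There is also a fully polynomial randomized approximation scheme (FPRAS) for their number.*

Case (A) settles the problem of [6], and case (B) gives the optimal form of the main theorem of [6]. Case (C) is a by-product. It improves the gap stated in [11] by a factor $4n^2$, although the main inequality of [11] together with the exact spectrum of a slice would already give $\lambda_2(L)\ge1$ in that case.

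The hypothesis in (A) cannot be relaxed to degree differences of at most two. Take three classes $\{u_i,v_i\}$ with $d(u_i)=3$, $d(v_i)=1$, $J_{ii}=0$, and $J_{ij}=2$ for $i\neq j$. The $u_i$ must form a triangle, and the $v_i$ are attached by one of the two derangements. These two realizations do not differ by a switch, so $\lambda_2(L)=0$.

### 1.4 Method and credit

We square the generator of a chain that resamples the neighbourhoods of two vertices. This method is due to Caputo [3] and was applied to switch chains in [8] and [11].

In [11], errors caused by disjoint vertex pairs are cancelled by a positive term summed over *all* vertex pairs. Here only pairs within a class are available, and that cancellation fails. Three ingredients replace it:

* a smaller error term for disjoint pairs (Lemma 7);
* a bound on the total error that uses almost regularity (Lemmas 9 and 10);
* a duality argument that gives the exact constant (Section 6).

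For (B) we also extend the three-row inequality of [8] to balance constraints (Lemma 5). The proofs below use only classical results as black boxes.

## 2. Connectivity and fibres

We use two classical theorems. Graphs with the same degrees are connected by switches [9]. Binary matrices with the same row and column sums are connected by interchanges of the two $2\times2$ permutation submatrices [13]. The next proof follows the strategy of [4].

**Lemma 4.** *In each of the cases (A), (B), (C), the switch graph is connected.*

*Proof.* Case (C) is [9]. For the others, let $u,v$ lie in one class, with $d_j(u)>d_j(v)$ and $d_l(u)<d_l(v)$. An edge $uv$ contributes equally to both sides of each inequality. So there are $x\in V_j$ and $y\in V_l$ outside $\{u,v\}$ such that $ux,vy$ are edges and $vx,uy$ are not. Switching them decreases $d_j(u)$ and $d_l(v)$ by one, increases $d_j(v)$ and $d_l(u)$ by one, and changes no other number $d_i(w)$.

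If a realization is unbalanced, choose $u,v,j$ with $d_j(u)\ge d_j(v)+2$. Almost regularity supplies a suitable $l$. The switch strictly decreases $\sum_{w,i}d_i(w)^2$, so every realization is connected to a balanced one.

For balanced realizations, each matrix $(d_j(v)-\lfloor\theta_{ij}\rfloor)_{v\in V_i,\,j\le k}$ is binary with fixed margins. The switch above carries out any interchange in one of these matrices and leaves the others unchanged. By [13], we can therefore make all the numbers $d_j(v)$ agree with those of a given balanced target. Finally, apply [9] inside each class and [13] between each two classes. All these steps preserve balance. ∎

Let $\mathcal P$ be the set of two-element sets contained in a class. For $a=\{u,v\}\in\mathcal P$, two members of $\Omega$ lie in the same *$a$-fibre* if they agree on:

* the graph induced on $V\setminus a$;
* whether $uv$ is an edge;
* the number of neighbours in $a$ of each $x\notin a$.

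Fix an $a$-fibre $F$. Let $C$ be the set of vertices outside $a$ with exactly one neighbour in $a$. For $x\in C$, put $\sigma_x=1$ if that neighbour is $u$, and $\sigma_x=-1$ otherwise. Set
$$C_j=C\cap V_j,\qquad s_j=\sum_{x\in C_j}\sigma_x=d_j(u)-d_j(v),\qquad \delta=d(u)-d(v).$$
Changing $\sigma$ preserves $J$, every $d_j(x)$ with $x\notin a$, and every sum $d_j(u)+d_j(v)$. Hence
$$F=\Bigl\{\sigma\in\{\pm1\}^C:\ \sum_x\sigma_x=\delta\Bigr\}\quad\text{in cases (A), (C)},\tag{1}$$
$$F=\Bigl\{\sigma\in\{\pm1\}^C:\ \sum_x\sigma_x=\delta,\ \ |s_j|\le1\text{ for all }j\Bigr\}\quad\text{in case (B)}.\tag{2}$$
For (2), note that two integers with a given sum and difference at most one are determined up to order. A set of the form (1) is called a *slice*.

For $b=\{x,y\}\subseteq C$, let $\tau_b$ transpose the coordinates $x,y$. In case (B) we use this operator only for $b\in\mathcal P$, so that it preserves $F$. On $\mathbb R^F$ define
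$$F_b=\{\sigma\in F:\sigma_x\ne\sigma_y\},\qquad \psi_b=\mathbf 1_{F_b}-\frac{|F_b|}{|F|},$$
$$S_b=\frac{I-\tau_b}{2},\qquad R_bf=\frac{\langle f,\psi_b\rangle}{|F_b|}\,\psi_b ,$$
with $R_b=0$ if $F_b$ is empty. If $F_b$ is nonempty, $R_b$ is positive semidefinite of rank at most one, and
$$\|R_b\|=1-|F_b|/|F|.\tag{3}$$

For disjoint $a,b\in\mathcal P$, define $S_{ab}$ and $R_{ab}$ on $\mathbb R^\Omega$ as follows. They act as $S_b$ and $R_b$ on each $a$-fibre with $b\subseteq C$, and as zero on the other $a$-fibres. The operator $S_{ab}$ projects onto the functions that change sign under the switch with diagonals $a,b$ and vanish where that switch is unavailable. In particular, $S_{ab}=S_{ba}$.

Let $E_a$ be the orthogonal projection that averages over $a$-fibres. Put
$$h_a=I-E_a,\qquad H=\sum_{a\in\mathcal P}h_a,$$
$$W^a=\sum_bS_{ab},\qquad R^a=\sum_bR_{ab},\qquad M^a=h_a+W^a-R^a,$$
where $b$ runs over the members of $\mathcal P$ disjoint from $a$.

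Finally, let $\Lambda^a$ be the weighted Laplacian of the switches within $\Omega$ that have $a$ as a diagonal. Such a switch gets weight $1/2$ if its other diagonal is in $\mathcal P$, and weight $1$ otherwise. Then
$$L=\sum_{a\in\mathcal P}\Lambda^a.\tag{4}$$
The operators $W^a,R^a,M^a,\Lambda^a$ are symmetric. They act separately on each $a$-fibre and annihilate the constants on it.

## 3. Overlapping pairs

Consider finitely many labelled *tokens*, each with a sign $\pm1$ and a colour. A *placement* puts each token at one of the sites $1,2,3$. The *charge* $q_j(r)$ is the sum of the signs of the tokens of colour $j$ at site $r$. We consider two kinds of spaces of placements.

* In a *plain* space there is one colour, and the charge of each site is prescribed.
* In a *balanced* space, $\sum_jq_j(r)$ is prescribed for each $r$, and $|q_j(r)-q_j(s)|\le1$ for all $j,r,s$.

Let $E_{rs}$ average over the placements in the space that have the same set of tokens at the third site. Put $K=E_{12}+E_{13}+E_{23}$.

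**Lemma 5.** *In either kind of space, if $Kf=\lambda f$ with $\lambda>2$, then $f$ is constant.*

The plain case is the three-row inequality of Fu, Qin and Wang [8]. The coupling in Step 2 is adapted from their proof.

*Proof.* We first show:

> $(*)$ Under the update $E_{rs}$, the law of the new charge array depends only on the old charge array. Given the new array, the colours are placed independently and uniformly.

In a plain space the array is fixed. In a balanced space, the values $q_j(r),q_j(s)$ are either kept or exchanged for each $j$. Exchanging the tokens of colour $j$ between $r$ and $s$ is a bijection, so all the resulting arrays are realized by equally many placements. The new array is therefore uniform among the admissible arrays that agree with the old one at the third site. In both cases, fixing the array leaves no constraint linking different colours. This proves $(*)$.

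*Step 1: labels do not matter.* Let $\tau$ exchange the positions of two tokens with the same sign and colour. It commutes with $K$, so $g=f-f\circ\tau$ satisfies $Kg=\lambda g$.

Choose a placement $\omega$ maximizing $|g|$, and two sites $r,s$ that between them hold both tokens. Then $\tau$ permutes the set over which $E_{rs}$ averages at $\omega$. Since $g\circ\tau=-g$, we get $E_{rs}g(\omega)=0$. Thus $\lambda|g(\omega)|\le2|g(\omega)|$, and $g=0$.

It follows that $f$ is a function of $(q,\nu)$, where $\nu_j(r)$ is the number of negative tokens of colour $j$ at $r$.

*Step 2: only charges matter.* Fix a colour $j$. Call two values of $(q,\nu)$ *adjacent* if they differ only by adding $e_s-e_r$ to $\nu_j$, for some $r\ne s$. Let $\Delta$ be the largest difference of $f$ between adjacent values, or zero if there are none.

Suppose $\Delta>0$. After renaming sites, it is attained at placements $\omega,\omega'$, where $\omega'$ arises from $\omega$ by moving one positive and one negative token of colour $j$ from site 1 to site 2. Then $E_{12}f(\omega)=E_{12}f(\omega')$.

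Now apply the update $E_{23}$ to both placements. By $(*)$, we can couple the updates so that they produce the same charge array and place all other colours identically. Let $c$ be the new value of $q_j(2)$. Suppose that in $\omega$, sites 2 and 3 together hold $P$ positive and $Q$ negative tokens of colour $j$. The new values $T,T'$ of $\nu_j(2)$ have laws
$$\mu(t)\propto\binom P{t+c}\binom Qt,\qquad \mu'(t)\propto\binom{P+1}{t+c}\binom{Q+1}t .$$
As functions of the integer $t$,
$$\mu(t)\propto(P+1-t-c)(Q+1-t)\,\mu'(t),\qquad \mu(t-1)\propto t(t+c)\,\mu'(t).$$
On the support of $\mu'$, the first multiplier is nonincreasing and the second is nondecreasing. So $T\le T'\le T+1$ in the stochastic order. The quantile coupling realizes both inequalities at once, and then the two outcomes are adjacent. Hence $|E_{23}f(\omega)-E_{23}f(\omega')|\le\Delta$.

The same argument, with $\omega$ and $\omega'$ interchanged, applies to $E_{13}$. Thus $\lambda\Delta\le2\Delta$, a contradiction. So $\Delta=0$.

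For fixed $q$, the possible vectors $\nu_j$ are the integer vectors with a fixed sum and with $\nu_j(r)\ge\max(0,-q_j(r))$. This set is connected under adjacency. Since $j$ was arbitrary, $f$ depends only on $q$. This completes the plain case.

*Step 3: the balanced case.* If the total charge of colour $j$ is $3t$, then $q_j=(t,t,t)$. If it is $3t\pm1$, then $q_j=(t,t,t)\pm e_r$ for some $r$. In that case, represent $q_j$ by one new token of sign $\pm$ at site $r$.

Every choice of these sites is realized by a placement of the original tokens, because the sites can be permuted separately for each colour. The only remaining constraint prescribes the total charge of the new tokens at each site. So the admissible charge arrays form a plain space. By the proof of $(*)$, each $E_{rs}$ acts on functions of $q$ as the corresponding operator of that plain space. The plain case now shows that $f$ is constant. ∎

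**Lemma 6.** *If $T$ is a set of three vertices in one class, then for all $f\in\mathbb R^\Omega$,*
$$\sum_{\substack{a,b\subset T,\ |a|=|b|=2\\ a\ne b}}\langle h_af,h_bf\rangle\ge0 .$$

*Proof.* Write $T=\{1,2,3\}\subseteq V_i$. Partition $\Omega$ into cells by fixing the graph on $V\setminus T$, the number of neighbours in $T$ of each $x\notin T$, and the number of edges inside $T$. For each pair $a\subset T$, every cell is a union of $a$-fibres.

Encode the graphs with the data of a given cell as follows. The treatment of the edges inside $T$ is taken from [11].

* A vertex $x\in V_j\setminus T$ with one neighbour in $T$ is a positive token of colour $j$ at that neighbour.
* A vertex $x\in V_j\setminus T$ with two neighbours in $T$ is a negative token of colour $j$ at its non-neighbour.
* If $T$ spans one edge, add a negative token of colour $i$ at the vertex outside that edge.
* If $T$ spans two edges, add a positive token of colour $i$ at their common vertex.

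This is a bijection between all graphs with the given data and all placements. These graphs share the matrix $J$ and the numbers $d_j(x)$ for $x\notin T$. For $r\in T$ we have $d_j(r)=c_j+q_j(r)$, where $c_j$ depends only on the cell.

In cases (A) and (C), the cell is therefore a plain space once colours are forgotten. In case (B) it is a balanced space, because three integers with a given sum and pairwise differences at most one are determined up to order.

Within the cell, a $\{1,2\}$-fibre is specified by the neighbours of $3$ outside $T$ and by whether $12$ is an edge. Equivalently, it is specified by the set of tokens at $3$. The same holds for the other two pairs. Hence $H_T=\sum_{a\subset T}h_a$ equals $3I-K$ on the cell.

By Lemma 5, its spectrum lies in $\{0\}\cup[1,3]$, so $H_T^2\succeq H_T$. Expanding and using $h_a^2=h_a$ gives the claim. ∎

## 4. Disjoint pairs

The next lemma refines the disjoint-pair estimate of [11], whose cell decomposition we follow. In [11] the error term on a fibre is the full orthogonal projection onto $\psi_b$. Our $R_b$ is smaller by the factor (3), and this saving is essential in Section 5.

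**Lemma 7.** *For disjoint $a,b\in\mathcal P$ and $f\in\mathbb R^\Omega$,*
$$2\langle h_af,h_bf\rangle\ge\langle f,(S_{ab}-R_{ab})f\rangle+\langle f,(S_{ba}-R_{ba})f\rangle .$$

*Proof.* Put $O=V\setminus(a\cup b)$. Partition $\Omega$ into cells by fixing:

* the graphs induced on $O$, on $a$ and on $b$;
* for each $w\in O$, its numbers of neighbours in $a$ and in $b$;
* the number $t$ of edges between $a$ and $b$.

Each cell is a union of $a$-fibres and a union of $b$-fibres, so we may work in one cell $Z$.

A graph with these data is a triple $(\alpha,\beta,X)$. Here $\alpha$ is its set of edges between $a$ and $O$, $\beta$ is its set of edges between $b$ and $O$, and $X$ is the $2\times2$ adjacency matrix between $a$ and $b$. Since each of $a,b$ lies within a class, all such graphs share the matrix $J$ and the numbers $d_j(w)$ for $w\in O$.

The prescribed degrees on $a$ determine the required row sums of $X$ from $\alpha$. Let $\mathcal A$ be the set of $\alpha$ for which both row sums lie in $\{0,1,2\}$. In case (B), also require that both vertices $v\in a\subseteq V_i$ satisfy $|d_j(v)-\theta_{ij}|<1$ for all $j$. This is a condition on $\alpha$ alone, because $b$ lies within a class. Define $\mathcal B$ in the same way, using column sums. Then $Z$ consists of the triples with $\alpha\in\mathcal A$, $\beta\in\mathcal B$, and $X$ having the required margins.

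If $t\ne2$, each choice of margins is realized by exactly one matrix. So $Z=\mathcal A\times\mathcal B$, and $E_a,E_b$ average over the two factors. Thus $h_a,h_b$ are commuting projections, and $\langle h_af,h_bf\rangle\ge0$. Also $S_{ab}=0$ on $Z$, so the inequality holds.

Now let $t=2$. Let $\mathcal A_0\subseteq\mathcal A$ correspond to row sums $(1,1)$, and put $\mathcal A_1=\mathcal A\setminus\mathcal A_0$. Define $\mathcal B_0,\mathcal B_1$ similarly. Listing the six matrices with two ones gives $Z=Z_0\sqcup Z_a\sqcup Z_b$, where
$$Z_0=\mathcal A_0\times\mathcal B_0\times\{\pm\},\qquad Z_a=\mathcal A_1\times\mathcal B_0,\qquad Z_b=\mathcal A_0\times\mathcal B_1 .$$
The sign distinguishes the two permutation matrices. The $a$-fibres are the level sets of $\beta$, and the $b$-fibres are the level sets of $\alpha$. If $Z_0$ is empty, then $Z$ is a single product and the previous argument applies. So assume $Z_0\neq\emptyset$.

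Decompose $\mathbb R^Z=U_0\oplus U_\alpha\oplus U_\beta\oplus U_*$ as follows.

* $U_0$ consists of the functions that are constant on each of the three pieces.
* $U_\alpha$ consists of the functions that, on each piece, depend only on $\alpha$ and have sum zero.
* $U_\beta$ is defined in the same way with $\beta$.
* $U_*$ is the orthogonal complement of these three spaces.

The decomposition is orthogonal because each piece is a product. The operator $E_a$ preserves $U_0$ and $U_\beta$. Its range lies in their sum, so it annihilates $U_\alpha$ and $U_*$. The symmetric statements hold for $E_b$. Writing $f=f_0+f_\alpha+f_\beta+f_*$, we get
$$\langle h_af,h_bf\rangle=\langle h_af_0,h_bf_0\rangle+\|h_bf_\alpha\|^2+\|h_af_\beta\|^2+\|f_*\|^2 .\tag{5}$$
The range of $S_{ab}$ consists of the functions supported on $Z_0$ that are odd in the sign. It lies in $U_*$, so
$$\|f_*\|^2\ge\langle f,S_{ab}f\rangle=\langle f,S_{ba}f\rangle.\tag{6}$$

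The function $h_af_0$ vanishes on $Z_b$ and equals a constant $\gamma$ on $Z_0$. The function $h_bf_0$ vanishes on $Z_a$ and equals a constant $\gamma'$ on $Z_0$. Hence
$$2\langle h_af_0,h_bf_0\rangle=2|Z_0|\gamma\gamma'\ge-|Z_0|\gamma^2-|Z_0|\gamma'^2.\tag{7}$$
The set $Z_0$ is the disjoint union of the sets $F_b$, over the $a$-fibres $F$ that meet it. Since $\mathbf 1_{Z_0}\in U_0$,
$$|Z_0|\gamma=\langle h_af,\mathbf 1_{Z_0}\rangle=\sum_F\langle f|_F,\psi_b\rangle .$$
By Cauchy–Schwarz,
$$|Z_0|\gamma^2\le\sum_F\frac{\langle f|_F,\psi_b\rangle^2}{|F_b|}=\langle f,R_{ab}f\rangle .$$
Similarly $|Z_0|\gamma'^2\le\langle f,R_{ba}f\rangle$. Together with (5)–(7), this proves the lemma. ∎

**Proposition 8.** $\displaystyle H^2\succeq\sum_{a\in\mathcal P}M^a$.

*Proof.* Expand $\|Hf\|^2=\sum_{a,b}\langle h_af,h_bf\rangle$. The diagonal terms give $\sum_a\langle f,h_af\rangle$. Two distinct intersecting members of $\mathcal P$ lie in a unique triple, and that triple lies within a class. By Lemma 6, these terms have nonnegative sum. By Lemma 7, the disjoint terms sum to at least $\sum_a\langle f,(W^a-R^a)f\rangle$. ∎

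## 5. The inequality on one fibre

### 5.1 Slices

Let $F$ be a slice (1) with $|F|\ge2$. Put $N=|C|$ and $r=(N-|\delta|)/2\ge1$. We use the following classical facts; see [5, 7].

There is an orthogonal decomposition $\mathbb R^F=Y_0\oplus\dots\oplus Y_r$ into pairwise non-isomorphic irreducible representations of the symmetric group on $C$. The sum $Y_0\oplus\dots\oplus Y_t$ is the space of polynomial functions of $\sigma$ of degree at most $t$. The operator
$$D=\sum_{b\subseteq C,\ |b|=2}(I-\tau_b)$$
acts on $Y_t$ as the scalar $t(N-t+1)$. In particular, $D\succeq NI\succeq2I$ on functions of sum zero.

Let $\Pi_t$ be the projection onto $Y_t$, with $\Pi_t=0$ for $t>r$. Under the uniform measure on $F$, two given coordinates differ with probability
$$p(N,\delta)=\frac{N^2-\delta^2}{2N(N-1)}.$$

**Lemma 9.** *Let $R^*=\sum_bR_b$, summed over all two-element subsets of $C$. If $N=2$, then $R^*=0$. If $N\ge3$, then*
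$$R^*=\frac{\delta^2}{2(N-2)}\,\Pi_1+p(N-2,\delta)\,\Pi_2,$$
*where the second term is omitted when $r=1$.*

*Proof.* If $N=2$, then $F_b=F$ and $\psi_b=0$. Let $N\ge3$. Each $\psi_b$ has sum zero and degree at most two, so the range of $R^*$ lies in $Y_1\oplus Y_2$. The operator $R^*$ is symmetric and commutes with permutations of $C$. It is therefore scalar on each $Y_t$.

Write $p=p(N,\delta)$. For $g\neq0$ of sum zero,
$$\frac{\langle g,R^*g\rangle}{\|g\|^2}=\frac{p}{\mathbb E[g^2]}\sum_b\mathbb E[g\mid F_b]^2 .$$

Take $g=\sigma_1-\sigma_2\in Y_1$, so that $\mathbb E[g^2]=4p$. By symmetry, $\mathbb E[g\mid F_b]=0$ unless $b$ contains exactly one of $1,2$. Given $F_b$, a coordinate in $b$ has mean $0$, and a coordinate outside $b$ has mean $\delta/(N-2)$. So each of the $2(N-2)$ remaining pairs gives $\pm\delta/(N-2)$. The scalar on $Y_1$ is $\delta^2/(2(N-2))$.

If $r\ge2$, take $g=(\sigma_1-\sigma_2)(\sigma_3-\sigma_4)$. It changes sign under both $(12)$ and $(34)$. So it is orthogonal to the constants and to every coordinate, and it lies in $Y_2$. With $p'=p(N-2,\delta)$, we have $\mathbb E[g^2]=16pp'$. The four pairs $b$ that meet both $\{1,2\}$ and $\{3,4\}$ give $\mathbb E[g\mid F_b]=\pm2p'$. Every other pair is preserved by $(12)$ or by $(34)$, and gives zero. The scalar on $Y_2$ is $p'$. ∎

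If $|\delta|\le1$, then $p(N,\delta)$ equals $N/(2(N-1))$ for even $N$ and $(N+1)/(2N)$ for odd $N$. Lemma 9 then gives
$$R^*=\tfrac12\Pi_1\ \ (N=3),\qquad R^*=\Pi_2\ \ (N=4),\qquad R^*\preceq\tfrac16\Pi_1+\tfrac23\Pi_2\ \ (N\ge5).\tag{8}$$
In particular, $\|R^*\|\le1$ whenever $|\delta|\le1$.

### 5.2 The local inequality

**Lemma 10.** *Let $F$ be an $a$-fibre with $|F|\ge2$. On the functions of sum zero on $F$, the operator $\Lambda^a$ is positive definite and*
$$M^a\succeq2(\Lambda^a)^{-1}.$$

*Proof.* We work on the functions of sum zero on $F$ and drop the superscript. Thus $M=I+W-R$, where $W=\sum S_b$ and $R=\sum R_b$ are summed over the pairs $b\subseteq C$ that belong to $\mathcal P$.

**Case (A).** Here $|\delta|\le1$, $\Lambda=D-W$, and $0\preceq W\preceq D/2$. In particular, $\Lambda$ is positive definite. The operators $D$ and $W$ commute. If their eigenvalues on a joint eigenspace are $\ell$ and $w$, then $0\le w\le\ell/2\le\ell-1$. So
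$$(1+w)(\ell-w)=\ell+w(\ell-1-w)\ge\ell .$$
This gives $2\Lambda^{-1}\preceq2D^{-1}(I+W)$. It therefore suffices to prove
$$R\preceq(I-2D^{-1})(I+W).\tag{9}$$
The right side is at least $I-2D^{-1}\succeq0$. Also $0\preceq R\preceq R^*$.

* *$N=2$.* Then $R=0$.
* *$N=3$.* Then $I-2D^{-1}=\frac13I$. If $C$ lies in one class, then $W=\frac32I$, and (9) reads $\frac12\le\frac56$. Otherwise at most one pair contributes to $R$, and $\|R\|\le\frac13$ by (3).
* *$N=4$.* The range of $R$ lies in $Y_2$, where $I-2D^{-1}$ equals $\frac23$. If $C$ lies in one class, then $W=3I$ on $Y_2$, and (9) reads $1\le\frac83$ there. If the contributing pairs form a triangle, then the identity $R_b=R_{C\setminus b}$ gives $R=\frac12R^*=\frac12\Pi_2$. In all other cases at most two pairs contribute, and $\|R\|\le\frac23$ by (3).
* *$N\ge5$.* The operator $I-2D^{-1}$ is at least $\frac35$ on $Y_1$ and at least $\frac34$ on $Y_2$. So (9) follows from (8).

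**Case (C).** All pairs contribute, so $\Lambda=W=D/2\succeq I$ and $R=R^*$. Since $|\delta|\le N-2$, Lemma 9 shows that $M$ is at least $1+N/2-(N-2)/2=2$ on $Y_1$. On $Y_t$ with $t\ge2$ we have $D\succeq6I$ and $R^*\preceq I$, so $M\succeq3I$ there. Thus $M\succeq2I\succeq2\Lambda^{-1}$.

**Case (B).** Put $N_j=|C_j|$. The group $\prod_j\operatorname{Sym}(C_j)$ acts on the fibre (2), and its orbits are the level sets of $s=(s_j)$. Each orbit is a product of slices. Since $|s_j|\in\{0,1\}$ is determined by the parity of $N_j$, all orbits have the same size.

Let $\mathcal I$ be the space of invariant functions of sum zero, and let $\mathcal I'$ be the space of functions with sum zero on every orbit. The operators $\Lambda,W,R$ commute with the group, so they preserve both spaces. We treat the two spaces separately.

For $b\subseteq C_j$, the event $F_b$ is unchanged when all coordinates in $C_j$ are negated. Consequently:

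> $(**)$ The joint law of the events $F_b$, $b\subseteq C_j$, is the same on every orbit. It equals their joint law on the slice with coordinates $C_j$ and sum $|s_j|$.

In particular, the average of $\psi_b$ over $\operatorname{Sym}(C_j)$ is zero.

*On $\mathcal I$.* Here $W=R=0$, so $M=I$. The vector $(s_j)_{N_j\text{ odd}}$ ranges over a slice. Whenever $s_j=1$ and $s_l=-1$, there are $(N_j+1)(N_l+1)/4\ge1$ switches within $F$ that exchange these two values. Since the orbits have equal size, $\Lambda$ restricted to $\mathcal I$ dominates the operator $D$ of that slice. Hence $\Lambda\succeq2I$ on $\mathcal I$, as required.

*On $\mathcal I'$.* Write $W=\sum_jW_j$, where $W_j=\sum_{b\subseteq C_j}S_b$. On each orbit, $W_j$ acts as $D/2$ on the $j$th factor. So the $W_j$ commute, and every nonzero eigenvalue of $W_j$ is at least $N_j/2\ge1$. Their common kernel consists of the invariant functions. Thus
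$$\Lambda\succeq W\succeq I\quad\text{on }\mathcal I'.$$

Let $\Psi_j$ be the span of the $\psi_b$ with $b\subseteq C_j$. It is zero if $N_j\le2$. It lies in $\ker W_l$ for $l\ne j$, and it is orthogonal to $\ker W_j$ by $(**)$. So the spaces $\Psi_j$ are mutually orthogonal. They all lie in the range of the spectral projection $\Pi$ of $W$ onto the eigenvalues that are at least $3/2$.

By $(**)$, the Gram matrix of the vectors $\psi_b/\sqrt{|F_b|}$ with $b\subseteq C_j$ is the same as on a slice with sum $0$ or $1$. By (8), $\sum_{b\subseteq C_j}R_b$ therefore has norm at most one. Since the $\Psi_j$ are orthogonal, $R\preceq\Pi$. On $\mathcal I'$ we conclude that
$$M\succeq I+W-\Pi\succeq2W^{-1}\succeq2\Lambda^{-1}.$$
The middle inequality holds because $1+w\ge2/w$ for $w\ge1$, and $w\ge2/w$ for $w\ge3/2$. The last holds because inversion reverses the order of positive definite operators. ∎

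## 6. Proofs of Theorem 1 and Corollary 2

The following duality step is a finite-dimensional form of Hörmander's $L^2$ argument, familiar from proofs of the Brascamp–Lieb variance inequality.

*Proof of Theorem 1.* A function in $\ker H$ is constant on all fibres, so it is unchanged by every switch within $\Omega$. By Lemma 4 it is constant. Hence every $f\in\mathbb R^\Omega$ of sum zero can be written as $f=Hg$.

For a positive definite operator $\Lambda$ and vectors $\phi,\chi$,
$$2\langle\phi,\chi\rangle\le\tfrac12\langle\phi,\Lambda\phi\rangle+2\langle\chi,\Lambda^{-1}\chi\rangle .$$
Apply this on each $a$-fibre with $\phi=h_af$ and $\chi=h_ag$. Fibres of size one contribute nothing. By Lemma 10,
$$2\langle h_af,h_ag\rangle\le\tfrac12\langle f,\Lambda^af\rangle+\langle g,M^ag\rangle .$$
Sum over $a\in\mathcal P$, and use (4) and Proposition 8:
$$2\|f\|^2=2\langle f,Hg\rangle\le\tfrac12\langle f,Lf\rangle+\|Hg\|^2=\tfrac12\langle f,Lf\rangle+\|f\|^2 .$$
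Thus $\langle f,Lf\rangle\ge2\|f\|^2$, which proves $\lambda_2(L)\ge2$.

For equality in (A) and (B), let $n\ge7$. Take a path $u,x,y,v$ and a disjoint clique on $n-4$ vertices, and join $x$ to the whole clique. The degree classes are $\{u,v\}$, $\{y\}$, the clique and $\{x\}$, with the distinct degrees $1,2,n-4,n-2$. The JDM forces everything except the perfect matching between $\{u,v\}$ and $\{x,y\}$. So there are exactly two realizations. Both are balanced, and they differ by a switch. Hence $\lambda_2(L)=2$.

In case (C), the degree sequence $(2,2,1,1,0,\dots,0)$ also has exactly two realizations, and they differ by a switch. ∎

*Proof of Corollary 2.* The transition matrix $P$ satisfies $I-P\succeq\kappa L$, so its spectral gap is at least $2\kappa$. Its eigenvalues are nonnegative and its stationary law is uniform. The standard bound [10, Chapter 12] gives
$$t_{\rm mix}(\varepsilon)\le\bigl\lceil t_{\rm rel}\,\ln(|\Omega|/\varepsilon)\bigr\rceil,$$
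and $|\Omega|\le2^{\binom n2}$. In the JDM example above, the chain of [6] moves between its two states with probability exactly $\kappa$. Its gap is then exactly $2\kappa$. ∎

## 7. Proof of Theorem 3

Fix the partition. Call a nonnegative integer symmetric matrix $J$ *feasible* if $J_{ij}\le|V_i||V_j|$ for $i\ne j$ and $J_{ii}\le\binom{|V_i|}2$. For feasible $J$, let $\Omega^*(J)$ be the set of graphs with edge counts $J$ whose degrees differ by at most one within each class.

The matrix $J$ determines the degree sum of each class, and hence its multiset of degrees. An almost regular instance has no realization unless $J$ is feasible and the prescribed degrees have these sums. Assume both conditions hold. Then $\Omega^*(J)$ is a disjoint union of $\prod_i\binom{|V_i|}{r_i}$ relabelled copies of the set of realizations, where $r_i$ is the degree sum of $V_i$ modulo $|V_i|$.

**Sampling.** If $u,v$ lie in one class and $\deg u\ge\deg v+2$, then some $w\notin\{u,v\}$ is adjacent to $u$ but not to $v$. Call the replacement of $uw$ by $vw$ a *shift*. It preserves $J$ and decreases the sum of the squared degrees.

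Start from any graph with edge counts $J$. At most $n^3$ shifts produce a member of $\Omega^*(J)$, and relabelling within classes gives a realization. From this starting state, Corollary 2 gives a sample within total variation distance $\eta$ of uniform, in time polynomial in $n$ and $\log\eta^{-1}$. A uniformly random relabelling within classes turns it into an equally accurate sample from $\Omega^*(J)$.

**Counting.** It suffices to approximate $|\Omega^*(J)|$. Let $J'$ arise from $J$ by decreasing one positive entry $J_{ij}=J_{ji}$ by one. Call $G\in\Omega^*(J)$ and $G'\in\Omega^*(J')$ *related* if their edge sets have symmetric difference of size at most five.

Every $G\in\Omega^*(J)$ is related to some $G'$. To see this, delete an edge of type $ij$. In a class whose degrees lay in $\{c,c+1\}$, an endpoint of that edge may now have degree $c-1$. While the class contains both a vertex of degree $c+1$ and a vertex of degree $c-1$, apply a shift to them, which makes both degrees $c$. At most two shifts are needed in total, and the result lies in $\Omega^*(J')$.

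Conversely, every $G'\in\Omega^*(J')$ has a non-edge of type $ij$, because $J$ is feasible. Adding it and making at most two shifts gives a related $G$.

Let $\phi(G)$ and $\phi'(G')$ count the graphs related to $G$ and to $G'$. These numbers lie in $[1,n^{10}]$ and can be computed in polynomial time by enumeration. Double counting gives
$$\frac{|\Omega^*(J)|}{|\Omega^*(J')|}=\frac{\mathbb E[\phi']}{\mathbb E[\phi]},$$
where the expectations are over the respective uniform measures.

Decrease $J$ to zero in $m\le\binom n2$ such steps, and note that $|\Omega^*(0)|=1$. Let $0<\varepsilon<1$, and assume $m\ge1$. Use independent samples with total variation error at most $\varepsilon/(20mn^{10})$. By Hoeffding's inequality, polynomially many samples estimate all $2m$ expectations to additive error $\varepsilon/(10m)$, simultaneously with probability at least $3/4$. Each expectation is at least one, so the relative errors are no larger. The product of the estimated ratios is then within a factor $1\pm\varepsilon$ of $|\Omega^*(J)|$. The running time is polynomial in $n$ and $1/\varepsilon$. ∎
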